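\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\co}{\colon\thinspace}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\GG}{\mathsf G}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Good boundary links that are not slice}
\author{Claude}
\date{Autonomous unpublished manuscript}

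\begin{abstract}
The topological $4$-dimensional surgery conjecture predicts that every good
boundary link is slice. We show that the Whitehead double of a five-component
link whose linking numbers vanish, and whose triple linking numbers are all
non-zero, is not topologically slice in any rational homology ball. No assumption is
made on the fundamental group of the slice complement. It follows that there are
non-slice good boundary links with any number $n\geq 2$ of components.
\end{abstract}

\maketitle

\section{Introduction} \label{introduction}

Topological surgery in dimension $4$ is closely tied to a question about classical
links. A boundary link is {\em good} if the cover of its complement associated to
the free group on the meridians has trivial first homology. For knots this means that
the Alexander polynomial is trivial, and Freedman proved that such knots are
topologically slice \cite{F83,FQ}. The basic examples with several components are
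the untwisted Whitehead doubles $Wh(L)$ of links $L$ with vanishing linking numbers.
The surgery conjecture for all groups is equivalent to the statement that good
boundary links are {\em freely} slice, that is, bound disjoint locally flat disks
whose complement has free fundamental group \cite{FQ}. This is known for large
families \cite{FT,CKP}.

The $A$-$B$ slice problem \cite{F86} was designed to detect a failure of this
statement. Its starting point is that a free slice complement maps to a wedge of
circles, and so can be cut along disjoint $3$-manifolds. Link homotopy gives an
obstruction when the cuts come from model decompositions \cite{FL,K}, although
it runs into serious difficulties in general \cite{K2,FK}. Two recent preprints of OpenAI
\cite{O1,O2} extract a different obstruction from a system of disjoint cuts, and use it to
disprove the disk embedding conjecture. All of these arguments begin with a map to a
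graph, and an arbitrary slice complement does not come with one. To our knowledge,
no good boundary link has been shown not to be topologically slice. (For smooth
obstructions see \cite{Le}.) We prove:

\begin{theorem} \label{main theorem}
Let $L\subset S^3$ be an $n$-component link with vanishing linking numbers. Suppose
that every sublink with at least $n/2$ components has a non-zero triple linking
number. Then $Wh(L)$, with any choice of clasp signs, is not topologically slice.
Moreover, the zero-framed surgery ${\mathcal S}^0(Wh(L))$ does not bound a compact
oriented topological $4$-manifold with the rational homology of $\vee^n S^1$.
\end{theorem}

For an example, take the product of ten pure braids on five strands, one for each
triple of strands, each tying its triple as the Borromean rings and all other
triples trivially. The closure $L_5$ has unknotted components and
$\bar\mu(ijl)=\pm1$ for all distinct $i,j,l$.

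The theorem says that the surgery problem for the slice complement has no solution even
up to rational homology, and even if the fundamental group is allowed to change.
The Wall obstruction of this problem vanishes \cite[Chapter 12]{FQ}, so $Wh(L)$ is
$h$-solvable in the sense of \cite{COT} for every $h$. Thus for links the intersection
of the solvable filtration is larger than the class of topologically slice
links. Also, Freedman's theorem on knots does not extend to any other number of
components:

\begin{cor} \label{two components}
For each $n\geq 2$ there is an $n$-component good boundary link which is not
topologically slice.
\end{cor}

The proof has two parts. The first is a lower bound for the second Betti number of
a $4$-manifold containing a system of disjoint cuts (theorem \ref{estimate}). The
second produces cuts from an arbitrary slice complement. Using Kielak's work on
virtual fibering \cite{Ki}, we find an infinite cyclic cover of a finite cover in
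which every long segment can be cut, at a cost in $b_2$ that does not depend on its
length. The lower bound grows with the length, and this is the contradiction.

The first part follows the strategy of \cite{O1,O2}. The following ideas appear there:
potentials of Chern--Simons type attached to the cuts; the ideal identities they
satisfy and the resulting correction step; truncation by $p$-th powers, with a
pairing of transverse graphs; and the use of triples among five cuts. In those
papers the characteristic $p$ depends on the cuts. Our bound depends on $p$, so $p$ has
to be chosen first. For this reason we replace $\mathfrak{sl}_2(\mathbb C)$ by a Lie
algebra which exists only in characteristic $p$. No result of \cite{O1,O2} is used in
the proofs. In the second part, the use of Novikov cohomology to study the kernel of a
map to $\Z$ is in the spirit of Fisher \cite{Fi}.

The Borromean rings do not satisfy the hypothesis of theorem \ref{main theorem},
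and we do not decide whether their Whitehead double is slice; see remark \ref{Borromean}.

\section{Whitehead doubles and cuts.} \label{cuts}

All manifolds are oriented, and $4$-manifolds are topological.

\begin{definition}
A {\em paired link} is a link $J\subset S^3$ with vanishing linking numbers whose
components are labeled $J_e^+,J_e^-$, with $e$ in a finite set $E$. Let $X$ be its
exterior. Denote by $M(J)$ any closed oriented $3$-manifold obtained from $X$ by
identifying, for each $e$, the boundary tori of $J_e^+$ and $J_e^-$ to a single torus
$T_e$, so that the two longitudes form a basis of $H_1(T_e)$.
\end{definition}

The main example is ${\mathcal S}^0(Wh(L))$. The Whitehead curve bounds a genus one
surface in the solid torus around a component $l_i$, and the surgery caps it off to a
torus $T_i$. The surgered solid torus, cut along $T_i$, is (pair of pants)$\times S^1$
with fiber the longitude of $l_i$, and the fibers on the two sides of $T_i$ meet once.
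(By the symmetry of the Whitehead link, this is the usual description of the boundary
of a self-plumbed $2$-handle.) Therefore
$${\mathcal S}^0(Wh(L))=M(L\cup L'),$$
where $L'$ is an untwisted parallel copy of $L$ and $l_i$ is paired with $l_i'$.

\begin{definition}
A {\em cut filling} of $M(J)$ is a compact connected $4$-manifold $K$ with
$\partial K=M(J)$, together with disjoint, compact, connected, bicollared proper
$3$-manifolds $Y_e\subset K$ such that $\partial Y_e=T_e$.
\end{definition}

The tori $T_e$ define a map $M(J)\to\vee_E S^1$. If it extends over $K$, then the cuts
$Y_e$ exist by transversality \cite[9.5]{FQ}. They play the role of the
hypersurfaces $A_i\cap B_i$ of the $A$-$B$ slice problem.

\begin{definition} \label{isolated}
Let $p$ be a prime. A {\em selection} $\varepsilon$ picks one component
$J_e^{\varepsilon(e)}$ of each pair. A family of disjoint three-element subsets
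$E_1,\ldots,E_m\subset E$ is {\em isolated} for $\varepsilon$ if the following holds.
Three components of $J$ with distinct indices in $E_1\cup\ldots\cup E_m$ have
$\bar\mu\not\equiv0 \pmod p$ exactly when they are the selected components of one of the
$E_j$. Let $m_p(J)$ be the largest $m$ such that every selection has an isolated family
of size $m$.
\end{definition}

\begin{theorem} \label{estimate}
If $p\geq5$ and $K$ is a cut filling of $M(J)$, then
$$m_p(J)\leq 2p^3\, b_2(K;\F_p).$$
\end{theorem}

There is no restriction on the topology of the cuts. The theorem is proved in sections
\ref{potentials} and \ref{obstruction}, and only its statement is used in section
\ref{slice}.

\section{Potentials in characteristic $p$.} \label{potentials}

Fix $p\geq5$ and let $k$ be the algebraic closure of $\F_p$. A {\em $p$-disk} $V$ is
given by its ring of functions $\OO(V)=k[v_1,\ldots,v_r]/(v_1^p,\ldots,v_r^p)$. The
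maximal ideal of such a ring, or of a quotient $R$ of one, is always denoted $\m$.
Since $x^p=0$ for $x\in\m$, any $r$ elements of $\m\subset R$ define a homomorphism
$\OO(V)\to R$. Elements of $\m\subset\OO(V)$ whose linear parts form a basis are a coordinate system.
Partial derivatives and differential forms are defined as usual; the module $\Omega$ of
$1$-forms is free on the $dv_i$.

\subsection{The gauge group}
Give $k[a,b]/(a^p,b^p)$ the Poisson bracket $[f,g]=f_ag_b-f_bg_a$, and let $\int f$ be the
coefficient of $a^{p-1}b^{p-1}$. The Hamiltonian Lie algebra
$$\g=\{f : \textstyle\int f=0\}/k$$
is simple and restricted, of dimension $p^2-2$ \cite[Chapter 4]{SF}. The form
$\la f,g\ra=\int fg$ is symmetric, invariant and non-degenerate. We use an orthonormal
basis to treat a $\g$-valued variable as a list of coordinates. Let $D$ multiply the
monomials of degree $j$ by $(2-j)/6$. This is a derivation of $\g$, and since
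complementary monomials have total degree $2p-2$,
\begin{equation} \label{Euler}
\la Dx,y\ra+\la x,Dy\ra=\la x,y\ra.
\end{equation}
This identity is the reason for the choice of $\g$.

Since $\g$ has no center, $D$ extends to a derivation of the restricted enveloping
Hopf algebra $u(\g)$. Let $\GG(R)$ be the group of group-like elements of
$u(\g)\otimes R$. The dual of $u(\g)$ is a truncated polynomial ring, so $\GG$ is a
$p$-disk, and $\GG(R)\to\GG(R/I)$ is onto for the rings considered here. If $g\equiv1$
mod $I$ then $g-1\in\g\otimes I$ mod $I^2$. Conjugation $\Ad_g$ preserves $\g\otimes R$
and the form. The elements $(Dg)g^{-1}$ and $(dg)g^{-1}$ are primitive, so they take
values in $\g$. Fix a linear projection $\pr\co u(\g)\to\g$.

\subsection{Representations}
Let $Z$ be a compact connected manifold. The functor
$R\mapsto{\rm Hom}(\pi_1Z,\GG(R))$ is represented by a ring $\OO(V_Z)/I_Z$, where
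$I_Z\subset\m^2$ and the $p$-disk $V_Z$ has tangent space $H^1(Z;\g)$.

More generally, consider any homomorphism $\rho\co\pi_1Z\to\GG(\OO(V)/I)$. A {\em lift} of
$\rho$ is a map of sets $g\mapsto\tilde g\in\GG(\OO(V))$ reducing to $\rho$. It defines
group cochains
$$r(g,h)=\pr\big(\tilde g\,\tilde h\,\widetilde{gh}^{\,-1}-1\big),\qquad
C(g)=(D\tilde g)\tilde g^{-1},\qquad A(g)=(d\tilde g)\tilde g^{-1},$$
with values in $\g\otimes I$, $\g\otimes\m$ and $\g\otimes\Omega$, and their cup products
$$s(g,h,l)=\la C(g),\Ad_{\tilde g}r(h,l)\ra,\qquad
\theta(g,h)=\la C(g),\Ad_{\tilde g}A(h)\ra .$$
Modulo $\m I$, the cochain $r$ is a cocycle with untwisted coefficients. Its class does
not depend on the lift, and it defines a natural map $o\co H_2(Z;\g)\to I/\m I$.

\begin{lem} \label{cochains}
{\rm(i)} For the universal representation, $o\co H_2(Z;\g)\to I_Z/\m I_Z$ is onto.

{\rm(ii)} Modulo $I^2$, $s$ is a cocycle. If the lift is changed and $z$ is a $3$-chain,
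then modulo $I^2$ the element $s(z)$ changes by the value of the $1$-form $-\theta(\partial z)$ on the
displacement of the lift.

{\rm(iii)} For any $3$-chain $z$,
$$d\,s(z)+\theta(\partial z)\equiv\big(\la DA\cup r\ra+\la Dr\cup A\ra\big)(z)
\pmod{\m I\,\Omega}.$$
In particular the left side lies in $I\Omega$.
\end{lem}

In (ii), $\theta(\partial z)$ is regarded as a form in the variables $\tilde g$.

\begin{proof}
(i) Otherwise $o$ maps to zero in $I_Z/I'$ for some ideal $\m I_Z\subset I'\subsetneq I_Z$. Since
$H^2(\pi_1Z)$ injects into $H^2(Z)$, the representation lifts to a homomorphism over
$\OO(V_Z)/I'$. This gives a section of $\OO(V_Z)/I'\to\OO(V_Z)/I_Z$. The section is onto on
$\m/\m^2$, hence onto, which is impossible for dimension reasons.

(ii) Let $\delta$ be the coboundary twisted by $\Ad_{\tilde g}$. Associativity gives
$\delta r\equiv0$ mod $I^2$. Applying $D$ and $d$ to the product
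$\tilde g\tilde h\widetilde{gh}{}^{-1}$ gives
\begin{equation} \label{coboundaries}
\delta C\equiv Dr \pmod{\m I},\qquad \delta A\equiv dr\pmod{I\Omega}.
\end{equation}
Thus $s=\la C\cup r\ra$ is a cocycle mod $I^2$. Replacing $\tilde g$ by $(1+b(g))\tilde g$,
with $b(g)\in\g\otimes I/I^2$, adds $\delta b$ to $r$. So it adds
$\la C\cup\delta b\ra=-\delta\la C\cup b\ra$ to $s$, as claimed.

(iii) We have $dC\equiv DA$ mod $\m\Omega$. By \eqref{coboundaries}, modulo $\m I\Omega$,
$$ds\equiv\la DA\cup r\ra+\la C\cup\delta A\ra,\qquad
\delta\theta\equiv\la Dr\cup A\ra-\la C\cup\delta A\ra .$$
Add these and evaluate on $z$.
\end{proof}

\subsection{The torus}
The fundamental cycle of a torus with basis $\alpha,\beta$ is $[\alpha|\beta]-[\beta|\alpha]$.
The value of $\theta$ on it is the pullback by $(\tilde\alpha,\tilde\beta)$ of a fixed
$1$-form $\Theta$ on the $p$-disk $\GG\times\GG$. In the coordinates
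$a=\pr(\tilde\alpha-1)$, $b=\pr(\tilde\beta-1)$, its part with linear coefficients is,
by \eqref{Euler},
$$\Theta_1=\la Da,db\ra-\la Db,da\ra=d\la Da,b\ra-\la b,da\ra .$$
Consider a substitution $v\mapsto v+w(v)$, with $w$ homogeneous of degree $\geq2$. Up to
exact forms and terms of higher degree, it adds $\iota_w d\Theta_1$ to $\Theta$. As
$d\Theta_1$ is non-degenerate, the higher terms of $\Theta$ can be removed one degree at a
time. We obtain coordinates $y\equiv a$, $\xi\equiv b$ mod $\m^2$ on $\GG\times\GG$, and a
function $\kappa\in\m^2$, with
\begin{equation} \label{Darboux}
\Theta=d\kappa-\la\xi,dy\ra .
\end{equation}
For $x\in\g$ define a function on $\GG\times\GG$ by
\begin{equation} \label{moment}
H_x(y,\xi)=\la x,\pr(\tilde\alpha\tilde\beta\tilde\alpha^{-1}\tilde\beta^{-1}-1)\ra
\equiv\la x,[y,\xi]\ra\pmod{\m^3}.
\end{equation}

\subsection{The potentials of a cut filling}
Let $K$ be a cut filling of $M(J)$, and set $c=2(p^2-2)\,b_2(K;\F_p)$. Let
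$\alpha_e,\beta_e\subset T_e$ be the longitudes of $J_e^-,J_e^+$ respectively. The map
$H_1(T_e;k)\to H_1(Y_e;k)$ has rank one. Interchanging the labels $\pm$ if necessary, assume that
$\alpha_e\neq0$ in $H_1(Y_e;k)$. Below, a variable without the index $e$ stands for the list
over all $e$.

\begin{propos} \label{potential proposition}
There are functions $S_e(u_e,y_e)\in\m^2$ and $\Phi(y,\xi)\in\m^3$, where $y_e,\xi_e$ are
$\g$-valued and $u_e$ is a finite list of variables, with the following properties.

{\rm(a)} $H_x(y_e,\partial S_e/\partial y_e)$ lies in the ideal $(\partial S_e/\partial u_e)$, for
all $x\in\g$.

{\rm(b)} Assign the variable $y_e$ to $J_e^+$ and $\xi_e$ to $J_e^-$. If $z_1,z_2,z_3$ are the
variables of three components with distinct indices and triple linking number $\bar\mu$,
then the cubic part of $\Phi$ trilinear in them is $\pm\bar\mu\,\la[z_1,z_2],z_3\ra$.

{\rm(c)} Set $S=\sum S_e$ and
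$$\Psi=S(u,y)-S(u',y')+\la\xi,y'\ra+\Phi(y,\xi).$$
There is a $p$-disk $V$, mapped to the $p$-disk with coordinates $(u,y,u',y',\xi)$, such that
$(u-u',y,\xi)$ is a coordinate system on $V$, and $\Psi|_V=\sum_{j=1}^c a_jb_j$ with $a_j,b_j\in\m$.
\end{propos}

\begin{proof}
Let $K_0$ be the result of cutting $K$ along all $Y_e$. It is connected, and its boundary is the
union of $X$ and two copies $Y_e^\pm$ of each cut. Join the tori to a base point in $X$ by arcs.
Orient $Y_e$ as $Y_e^+\subset\partial K_0$. Orienting $\alpha_e,\beta_e$ suitably, choose relative
fundamental cycles $z_e$ of $Y_e$ with $\partial z_e=[\alpha_e|\beta_e]-[\beta_e|\alpha_e]$,
and $z_X$ of $X$, so that
$$z_X+\sum_e(z_e^+-z_e^-)$$
is a fundamental cycle of $\partial K_0$. We use simplices with all vertices at the base point
(collapsing the arcs), and regard them as group chains.

\smallskip
{\em The cuts.} Fix a lift of the universal representation of $\pi_1Y_e$, and write $I=I_{Y_e}$. Its values on
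$\alpha_e,\beta_e$ make $y,\xi,\kappa$ functions on $V_{Y_e}$. Since $\alpha_e\neq0$ in
homology, $y=y_e$ extends to a coordinate system $(u_e,y_e)$. Set $S_e=s(z_e)+\kappa$. By lemma
\ref{cochains}(iii) and \eqref{Darboux},
\begin{equation} \label{dS}
\partial S_e/\partial y_e\equiv\xi\pmod I,\qquad \partial S_e/\partial u_e\in I .
\end{equation}
The directions $\partial/\partial u_e$ at the origin span the classes in $H^1(Y_e;\g)$ vanishing on
$\alpha_e$. These vanish on $T_e$, so they form $H^1(Y_e,T_e;\g)\cong H_2(Y_e;\g)$. By lemma
\ref{cochains}(iii), commutativity of the cup product and \eqref{Euler}, the derivative of $S_e$
along such a class $a$ is $\la a\cup r\ra(z_e)$ mod $\m I$. Up to sign this is the value of $o$
on the dual of $a$. Lemma \ref{cochains}(i) and Nakayama's lemma give
\begin{equation} \label{gradient}
I_{Y_e}=(\partial S_e/\partial u_e).
\end{equation}
As $\alpha_e$ and $\beta_e$ commute, $H_x(y,\xi)\in I$. This proves (a).

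\smallskip
{\em The link exterior.} A lift of the universal representation of $\pi_1X$ gives functions
$y_e^\pm,\xi_e^\pm,\kappa_e^\pm$ on $V_X$. The curves $\alpha_e^+,\beta_e^-$ are homologous to the
meridians up to sign, so $y_e=y_e^+$ and $\xi_e=\xi_e^-$ are coordinates on $V_X$. The longitudes
are null-homologous, so $\xi_e^+,y_e^-\in\m^2$. Set
$$\Phi=s(z_X)-\sum_e\big(\kappa_e^+-\kappa_e^-+\la\xi_e^-,y_e^-\ra\big).$$
Lemma \ref{cochains}(iii) and \eqref{Darboux} give
\begin{equation} \label{dPhi}
d\Phi\equiv-\sum_e\big(\la\xi_e^+,dy_e\ra+\la y_e^-,d\xi_e\ra\big)\pmod{I_X\Omega}.
\end{equation}
Since the linking numbers vanish, the quotient of $\pi_1X$ by triple commutators is free
$2$-step nilpotent on the meridians $m_i$, and in it the $i$-th longitude is
$\prod_{j<l}[m_j,m_l]^{\pm\bar\mu(ijl)}$ \cite{M}. The group $\GG(\OO(V_X)/\m^3)$ is $2$-step
nilpotent, so $I_X\subset\m^3$. Modulo $\m^3$ and terms in the variables of index $e$, the
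functions $\xi_e^+,y_e^-$ are therefore the corresponding sums $\sum\pm\bar\mu(ijl)[z_j,z_l]$, where $z_j$ is the variable of the $j$-th component.
Now \eqref{dPhi} gives $\Phi\in\m^3$ and (b).

\smallskip
{\em The $4$-manifold.} Write $V_0,I_0$ for $V_{K_0},I_{K_0}$, and lift the universal
representation of $\pi_1K_0$. This gives functions $y_e^\pm,\xi_e^\pm$ on $V_0$. The restrictions of the
representation to $Y_e^\pm$ and $X$ are classified by homomorphisms to $\OO(V_0)/I_0$. Lift these to
$\OO(V_0)$, taking $y=y^+$, $y'=y^-$ and $\xi=\xi^-$, where the primed coordinates belong to the $Y_e^-$.
The result is a map $f=(u,y,u',y',\xi)$ defined on $V_0$.

By lemma \ref{cochains}(ii) and \eqref{Darboux}, the expression defining $S_e$ is unchanged mod
$I_0^2$ under a change of lift which fixes $y_e$. The same holds for $\Phi$ and a change of lift fixing
$y^+,\xi^-$. So $f^*\Psi$ may be computed mod $I_0^2$ using the lift on $K_0$. There it is the value
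of the cocycle $s$ on the fundamental cycle of $\partial K_0$, which is null-homologous. Together with
\eqref{dS} and \eqref{dPhi}, this gives
$$f^*\Psi\in I_0^2,\qquad f^*(\partial\Psi/\partial y'),\ f^*(\partial\Psi/\partial\xi)\in I_0 .$$
Write $w=(u,u')$. The Mayer--Vietoris sequence
$\bigoplus H_2(Y_e)\to H_2(K_0)\to H_2(K)$, lemma \ref{cochains}(i) and \eqref{gradient} show that
$I_0$ is generated by the $f^*(\partial\Psi/\partial w_i)$ and $c/2$ further elements $a_j$.

Since $\partial S/\partial u\in\m^2$, the quadratic part of $\Psi$ has the form
$q(y)-q(y')+\la\xi,y'\ra$. It is non-degenerate in $(\xi,y')$. The Morse lemma with parameters
replaces $\xi,y'$ by coordinates $\bar\xi,\bar y$ in which
$$\Psi=\la\bar\xi,\bar y\ra+\Psi_0(w,y).$$
Here $\bar y\equiv y'$ and $\bar\xi\equiv\xi+(\text{linear in }y')$ mod $\m^2$. The functions
$\bar\xi,\bar y$ generate the same ideal as $\partial\Psi/\partial\xi,\partial\Psi/\partial y'$, so they
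pull back into $I_0$. Hence $f^*\Psi_0\in I_0^2$, and $g_i=f^*(\partial\Psi_0/\partial w_i)$ agrees
with $f^*(\partial\Psi/\partial w_i)$ mod $\m I_0$. Thus the $g_i$ and $a_j$ generate $I_0$, and
$$f^*\Psi_0=g^TQg+\sum_{j\leq c/2}a_jb_j$$
for some matrix $Q$ and $b_j\in I_0$. Replace the component $w$ of $f$ by $w+xg$, with $x$ a
matrix over $\OO(V_0)$. By Taylor's formula this adds $g^T(x+x^TP(xg)x)g$ to $f^*\Psi_0$, where $P$ is a polynomial matrix. Its
values have entries in $\m$, because the Hessian of $\Psi_0$ in $w$ vanishes at the origin. So the equation
$x=-Q-x^TP(xg)x$ can be solved by iteration. After this correction $f^*\Psi_0$ is a sum of $c/2$
products of two elements of $\m$, and the derivative of $f$ at the origin has not changed.

The derivative of $(u-u',y-y')$ is the Mayer--Vietoris map $H^1(K_0;\g)\to\bigoplus H^1(Y_e;\g)$,
whose cokernel injects into $H^2(K;\g)$. The derivative of $y'$ is zero. So the derivative of
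$(u-u',y)$ has cokernel of dimension at most $c/2$. Restrict $(w,y)$ to a coordinate subdisk of $V_0$ complementary to
the kernel of this derivative. Then adjoin at most $c/2$ new variables, adding linear functions of
them to $(u,y)$, so that $(u-u',y)$ becomes a coordinate system. Since $\Psi_0\in\m^2$, each new variable
adds one product of two elements of $\m$. Finally let $V$ be the product of this $p$-disk with the
$\bar\xi$-disk, and set $\bar y=0$. On $V$ we have $\xi\equiv\bar\xi$ mod $\m^2$, and (c) follows.
\end{proof}

\section{An obstruction for cut fillings.} \label{obstruction}

In this section we prove theorem \ref{estimate}. Proposition \ref{potential proposition} is first converted
into an upper bound for the order of the pole of a certain operator in a formal parameter $\hbar$.
Then each triple of an isolated family is shown to contribute one to this order.

\subsection{Lattices}
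Extend the scalars to $k((\hbar))$, and call a form {\em integral} if its coefficients are in $k[[\hbar]]$.
For $f\in\m^2$ let $\Exp(f)$ be the function with constant term $1$ satisfying
$d\Exp(f)=\Exp(f)\,df$. It is unique, because only the constants are closed. Hence it is
compatible with substitutions and takes sums to products. It exists because, for $a,b\in\m$, one has
$(ab)^{p-1}d(ab)=0$ and therefore
\begin{equation} \label{exp}
\Exp(ab)=\sum_{i<p}(ab)^i/i!\,.
\end{equation}

Let $\Lambda_e$ be the de Rham cohomology over $k$ of the $p$-disk with coordinates $u_e$. Forms in $u_e$
depending on the parameter $y_e$ have cohomology
$${\mathcal V}_e=\Lambda_e\otimes k[y_e]/(y_e^p)\otimes k((\hbar)),$$
where $(y_e^p)$ is generated by the $p$-th powers of the coordinates. Let $\MM_e\subset{\mathcal V}_e$ consist of the classes of closed forms $\Exp(S_e/\hbar)\,\omega$
with $\omega$ integral. This is a $k[[\hbar]]$-lattice of full rank. It is the cohomology, modulo torsion,
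of the complex of integral forms with differential $\nabla=\hbar d_u+d_uS_e\wedge$. By the K\"unneth
theorem, $\MM=\bigotimes\MM_e$ is the lattice defined in the same way by $S$.

Write $\partial=\partial/\partial y$, and let $\Pi$ be the operator taking a function of $y$ to its constant
term. In $H_x(y,\hbar\partial)$ the derivatives are placed on the right. Define coefficients
$c_{ab}\in k[\hbar^{-1}]$, indexed by multi-indices, by
$$\Exp(-\Phi/\hbar)=\sum c_{ab}\,y^a\xi^b .$$

\begin{lem} \label{lattices}
{\rm(i)} $\MM_e$ is preserved by the components of $y_e$ and of $\hbar\,\partial/\partial y_e$, and by the operators
$\eta_x=\hbar^{-1}H_x(y_e,\hbar\,\partial/\partial y_e)$.

{\rm(ii)} There is $A\in\End_k(\bigotimes\Lambda_e)$ with $\tr A=1$ such that the operator
$$T=A\otimes\sum c_{ab}\,y^a\,\Pi\,(\hbar\partial)^b$$
satisfies $\hbar^{(p-1)c}\,T\MM\subset\MM$.
\end{lem}

\begin{proof}
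(i) On the factor $\omega$, the operator $\hbar\partial$ acts as $\hbar\partial+\partial S_e$, which is
integral. Modulo $\hbar$, the operator $\hbar\eta_x$ acts as multiplication by $H_x(y_e,\partial S_e)$. By
proposition \ref{potential proposition}(a) this function is $v(S_e)$ for a vector field $v$ in the
$u_e$ directions, and $\nabla\iota_v+\iota_v\nabla\equiv v(S_e)$ mod $\hbar$. So if $\omega$ is an integral
cocycle, then $\hbar\eta_x\omega-\nabla\iota_v\omega$ is $\hbar$ times an integral cocycle.

(ii) On the $p$-disk $V$ of proposition \ref{potential proposition}(c), write $u'=h(u-u',y,\xi)$ and
$y'=g(u-u',y,\xi)$. Then $V$ is the zero set of the functions $\phi_i=u'_i-h_i(u-u',y,\xi)$ in the
$p$-disk with coordinates $(u,u',y,\xi)$. Treat $y,\xi$ as parameters, and set
$$\Delta=\bigwedge_i\phi_i^{p-1}d\phi_i,\qquad Q\omega=\int_{u'}\omega(u')\wedge\Delta .$$
The integral extracts the coefficient of $\bigwedge (u_i')^{p-1}du_i'$, written on the right. It commutes
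with $d$, and $\Delta$ is closed, so $Q$ is a chain map of degree zero. Note that $\phi_i\Delta=0$.

The expression $\phi^{p-1}d\phi$ is additive in $\phi\in\m$ modulo exact forms: the defect is the differential of
the integer polynomial $((a+b)^p-a^p-b^p)/p$. It vanishes on products of two elements of $\m$, and on the
parameters. So the cohomology class of $\Delta$ depends only on the parts of the $\phi_i$ linear in $u,u'$.
Hence $Q$ induces an operator $Q_0\in\End_k(\bigotimes\Lambda_e)$ independent of $y,\xi$. By the Hopf trace
formula, the alternating trace of $Q_0$ can be computed on forms, at $y=\xi=0$. There it is the integral of
the restriction of $\Delta$ to the diagonal $u=u'$. On the diagonal $\phi_i=u_i$, so this integral is $1$. Let
$A=(-1)^{\deg}Q_0$. Since $(-1)^{\deg}$ preserves $\MM$, it suffices to prove the bound with $Q_0$ in place of $A$.

Let $\omega=\Exp(S/\hbar)\omega_0$ be closed, with $\omega_0$ integral. Consider
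$$\widehat\omega=\Exp(-\la\xi,y'\ra/\hbar)\prod_i(\xi_i-\hbar\,\partial/\partial y'_i)^{p-1}\,\omega(u',y'),$$
where the product is over all scalar coordinates. Since $(\xi_i-\hbar\,\partial/\partial y_i')^p=0$, this
form does not depend on $y'$. Setting $y'=0$ gives
$$\widehat\omega=\sum_b\Big(\prod_i\xi_i^{p-1-b_i}\Big)\big((\hbar\partial)^b\omega\big)(u',0).$$
Therefore the image of $[\omega]$ under our operator is represented by the coefficient of $\prod\xi_i^{p-1}$ in
the closed form $\Exp(-\Phi/\hbar)\,Q\widehat\omega$. On the other hand, the definition of $\widehat\omega$ gives
$$\Exp(-\Phi/\hbar)\,\widehat\omega=\Exp(S(u,y)/\hbar)\,\Exp(-\Psi/\hbar)\,\omega_1$$
with $\omega_1$ integral. The left side does not depend on $y'$, so we may substitute $y'=g(u-u',y,\xi)$ on the right.
After multiplication by $\Delta$, only the restriction of $\Exp(-\Psi/\hbar)$ to $V$ matters. This restriction is
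$\prod_{j\leq c}\Exp(-a_jb_j/\hbar)$, which by \eqref{exp} has a pole of order at most $(p-1)c$.
\end{proof}

\subsection{The two sides of a cut}
Fix $e$. Give $\hbar$ weight $2$, the coordinates $y_e$ weight $1$, and $\Lambda_e$ weight $0$. Let $\EE_j$ be
the set of $k((\hbar))$-linear operators on ${\mathcal V}_e$ which raise the weight by at least $j$. The trace of an element of $\EE_j$
has order at least $j/2$ in $\hbar$. Let ${\mathcal A}$ be the ring of operators preserving $\MM_e$. For
$\ell\in\g$ consider the operators of weight $1$
$$\ell^+=\la\ell,y_e\ra\,\Pi,\qquad \ell^-=\Pi\,\la\ell,\hbar\partial\ra .$$
The next lemma takes the place of the identity $I_\lambda(A)+I_\lambda(B)=1$, proved for model decompositions
in \cite{K}.

\begin{lem} \label{duality}
There are linear functionals $t^+,t^-$ on $\End_k(\Lambda_e)$ with $t^++t^-=\tr$ and the following property. For each
sign and each $x\in\g$ there are $R\in{\mathcal A}\cap\EE_{-1}$ and $R_0\in{\mathcal A}\cap\EE_0$ such that, for all
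$B\in\End_k(\Lambda_e)$ and $\ell\in\g$,
$$\tr\big(R\,(B\otimes\ell^\pm)\big)\equiv t^\pm(B)\,\la x,\ell\ra,\qquad
\tr\big(R_0\,(B\otimes\Pi)\big)\equiv t^\pm(B)\pmod\hbar .$$
\end{lem}

\begin{proof}
Each $R\in{\mathcal A}\cap\EE_{-1}$ defines a bilinear form
$(B,\ell)\mapsto\tr(R(B\otimes\ell^\pm))$ mod $\hbar$. The operator $\eta_x$ lies in ${\mathcal A}\cap\EE_0$. By
\eqref{moment} its part of weight $0$ is $\la[x,y_e],\partial\ra$, whose commutator with $\ell^\pm$ is $-[x,\ell]^\pm$.
Replacing $R$ by $[\eta_x,R]$, we see that for each sign these bilinear forms make up a $\g$-submodule of
$\End(\Lambda_e)^*\otimes\g^*$. Since $\g$ is simple and $k$ is algebraically closed, this submodule is
$N^\pm\otimes\g^*$ for a subspace $N^\pm\subset\End(\Lambda_e)^*$.

Fix $\ell$ with $\la\ell,\ell\ra=1$. For any $t^\pm\in N^\pm$ the operator $R$ exists by definition. If $R$ is the
operator for $x=\ell$, we can take $R_0=R\la\ell,y_e\ra$ or $R_0=\la\ell,\hbar\partial\ra R$, according to the sign. It
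remains to show that $\tr\in N^++N^-$, that is, that $\tr B=0$ whenever $B$ is annihilated by $N^+$ and $N^-$.

Pair two operators by the constant term of the trace of their product. The annihilators of the lattices
${\mathcal A}$ and $\EE_{-1}$ are $\hbar{\mathcal A}$ and $\EE_2$, so the annihilator of their intersection is
$\hbar{\mathcal A}+\EE_2$. For $B$ as above it follows that $B\otimes\ell^\pm\equiv\hbar R^\pm$ mod $\EE_2$, with
$R^\pm\in{\mathcal A}\cap\EE_{-1}$. Since $\ell^-\ell^+=\hbar\Pi$,
$$B^2\otimes\Pi\equiv\hbar R^-R^+\pmod{\EE_1}.$$
Both sides lie in $\EE_0$, and $(\hbar R^-R^+)^j\in\hbar^j{\mathcal A}\subset\EE_1$ for large $j$. Thus
$B^{2j}\otimes\Pi$, which has weight $0$, lies in $\EE_1$ and so vanishes. Hence $B$ is nilpotent and $\tr B=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{estimate}]
Apply lemma \ref{duality} to each cut. Since
$$1=\tr A=\sum_\varepsilon\Big(\bigotimes_e t_e^{\varepsilon(e)}\Big)(A),$$
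there is a selection $\varepsilon$ whose term $\tau$ in this sum is non-zero. Let $E_1,\ldots,E_m$ be an isolated
family for $\varepsilon$, with $m=m_p(J)$. Choose $x_1,x_2,x_3\in\g$ with $\la[x_1,x_2],x_3\ra\neq0$. For the three
indices $e$ in each $E_j$, let $R_e$ be the operators $R$ of lemma \ref{duality} for the signs $\varepsilon(e)$ and the
vectors $x_1,x_2,x_3$ respectively. For every other index let $R_e$ be the operator $R_0$ for the sign $\varepsilon(e)$. By lemma
\ref{lattices}(ii), the series
$$\sigma=\tr\Big(\big(\bigotimes_e R_e\big)\,T\Big)$$
has a pole of order at most $(p-1)c$.

We claim that its pole has order $m$. By \eqref{exp}, each term of $\Exp(-\Phi/\hbar)$ is a constant times $\hbar^{-i}$
times a product of $i$ monomials of $\Phi$. Let $n_e$ be its degree in $(y_e,\xi_e)$. Since $\Phi\in\m^3$, we have
$i\leq\sum n_e/3$. The corresponding operator has weight $n_e$ in the factor ${\mathcal V}_e$. So its contribution to
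$\sigma$ has order in $\hbar$ at least
$$\sum_{e\in\bigcup E_j}\Big(\Big\lfloor\frac{n_e}2\Big\rfloor-\frac{n_e}3\Big)+
\sum_{e\notin\bigcup E_j}\Big(\Big\lceil\frac{n_e}2\Big\rceil-\frac{n_e}3\Big).$$
A summand of the first kind is at least $-1/3$, with equality only for $n_e=1$. A summand of the second kind is at
least $0$, with equality only for $n_e=0$. Thus the order is at least $-m$. The coefficient of $\hbar^{-m}$ comes
from products of $m$ cubic monomials which use each index in $\bigcup E_j$ once and use no other index. By
definition \ref{isolated} and proposition \ref{potential proposition}(b), the sum of these products is
$\pm\prod_j\bar\mu_j\la[z_{j1},z_{j2}],z_{j3}\ra$. Here $z_{j1},z_{j2},z_{j3}$ are the variables of the selected
components of $E_j$, and $\bar\mu_j\neq0$ in $k$. By lemma \ref{duality}, the coefficient of $\hbar^{-m}$ in $\sigma$ is
$$\pm\,\tau\,\la[x_1,x_2],x_3\ra^m\prod_j\bar\mu_j\neq0 .$$
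Hence $m\leq(p-1)c\leq2p^3\,b_2(K;\F_p)$.
\end{proof}

\section{Cutting a slice complement.} \label{slice}

Let $L$ be as in theorem \ref{main theorem}. Suppose that $M={\mathcal S}^0(Wh(L))=M(L\cup L')$ bounds a compact
$4$-manifold $W$ with the rational homology of $\vee^nS^1$. The exterior of a system of slice disks in a rational homology ball is such a
manifold. The following lemma contradicts theorem \ref{estimate}, and so it proves theorem \ref{main theorem}.

\begin{lem} \label{main lemma}
Given $W$, there are a prime $p\geq5$, paired links $J_h$ and cut fillings $K_h$ of $M(J_h)$, such that
$b_2(K_h;\F_p)$ is bounded and $m_p(J_h)\to\infty$ as $h\to\infty$.
\end{lem}

The cuts will come from a criterion for free factors; results of this kind are discussed in \cite[Chapter IV]{DD}.
A {\em derivation} on a group is a map to a module satisfying $\partial(ab)=\partial a+a\,\partial b$.

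\begin{lem} \label{free factor}
Let $A$ be a finitely generated torsion-free group and $x_1,\ldots,x_r\in A$, $r\geq1$. Suppose there are derivations
$\partial_i\co A\to\Q A$ with $\partial_ix_j=\delta_{ij}$. Then the $x_i$ freely generate a free factor of $A$.
\end{lem}

\begin{proof}
Let $F$ be the subgroup generated by the $x_i$. An embedded circuit in its Cayley graph would give a relation $w=1$
with some $\partial_iw\neq0$. So $F$ is free on the $x_i$. Let $A_0$ be a free factor of $A$ of minimal rank containing
$F$. Composing with the projection $\Q A\to\Q A_0$, we may assume that $A=A_0$. The derivation
$$\partial a=a-1-\sum_i(\partial_ia)(x_i-1)$$
vanishes on $F$. Suppose it is non-zero. It is not of the form $a\mapsto(a-1)b$, since the infinite group $F$ fixes no
non-zero $b\in\Q A$. Clearing denominators, we get a non-zero element of the kernel of
$H^1(A;\Z A)\to H^1(F;\Z A)$. Swarup's relative form of Stallings' theorem \cite{Sw} states that in this situation $A$
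splits non-trivially over a finite subgroup, with $F$ conjugate into a vertex group. As $A$ is torsion-free, $F$ lies in a
proper free factor, contradicting minimality. So $\partial=0$. Applying $\partial a$ to the trivial coset in $\Q[A/F]$ gives $a\in F$ for all $a$.
\end{proof}

\subsection{An infinite cyclic cover}
Let $X$ be the exterior of $L\cup L'$. Let $\Gamma\subset M$ be a wedge of circles $x_1,\ldots,x_n$, based in $X$ and dual to
the tori $T_i$. In any cover of $M$ induced from $\vee^nS^1$, every loop in a copy of $X$ is null-homologous. Indeed,
$H_1(X)$ is carried by the tori, and the homology of each torus is spanned by two longitudes, which bound in the adjacent copies of $X$.

By duality $H_1(W,M;\Q)=0$, and so $H_*(W,\Gamma;\Q)=0$. Fix an odd prime $q$ with $H_*(W,\Gamma;\F_q)=0$. Set
$$P_0=\pi_1W,\qquad P_{i+1}=[P_i,P_i]P_i^q,\qquad G=P_0\Big/\bigcap_iP_i,$$
and let $G_i$ be the image of $P_i$ in $G$. By the previous paragraph and induction, $\pi_1X$ maps into every $P_i$. So it maps
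trivially to $G$.

Let $(W_i,\Gamma_i)$ be the cover corresponding to $G_i$. The module $\F_q[G/G_i]$ has a filtration with trivial
quotients, so $H_*(W_i,\Gamma_i;\F_q)=0$. Hence $H_*(W_i,\Gamma_i;\Z_{(q)})=0$, and $H_1(P_i)$ has no $q$-torsion.
Thus $P_i\to P_i/P_{i+1}$ factors through the free abelian group $H_1(P_i)/{\rm torsion}$, and this group is a quotient of
$G_i$. This says that $G$ is residually finite rationally solvable (RFRS). In particular it is torsion-free. Also
$$b_1(G_i)=b_1(W_i)=(n-1)[G:G_i]+1.$$

For homological purposes replace $(W,\Gamma)$ by a finite CW pair with one vertex, and let $(\widetilde W,\widetilde\Gamma)$ be its $G$-cover.
By L\"uck's theorem \cite{Lu}, the $L^2$-Betti numbers of this cover are the limits of the normalized Betti numbers of the finite covers. So
they vanish for the pair, and $b_1^{(2)}(\widetilde W)=n-1$. For a finitely generated group the corresponding
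statement is the inequality $b_1^{(2)}(G)\geq\limsup b_1(G_i)/[G:G_i]$ of L\"uck and Osin \cite{LO}. Thus $b_1^{(2)}(G)\geq n-1$.

We use the following theorem of Kielak \cite[Theorem 5.2]{Ki}; see also \cite[Theorem 7.1]{OS}.
{\sl Consider a finite complex of finitely generated free modules over the rational group ring of an infinite, finitely generated RFRS
group. If its $L^2$-Betti numbers vanish, then there are a finite index subgroup $H$ and an epimorphism
$\psi\co H\to\Z$ such that the complex, viewed over $\Q H$, becomes acyclic over the Novikov ring ${\mathcal N}=\Q N((t))$.}
Here $N=\ker\psi$ and $\psi(t)=1$. Apply this to the group $G_1$ and the complex $C_*(\widetilde W,\widetilde\Gamma;\Q)$.
We obtain $H\subset G_1$ and $\psi$. Let $(W_H,\Gamma_H)$ and $(\widehat W,\widehat\Gamma)$ be the covers of
$(W,\Gamma)$ corresponding to $H$ and $N$.

The graph $\widehat\Gamma$ has vertex set $N\backslash G$, and may be disconnected. It has no loops or multiple edges, since
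it covers the Cayley graph of $G/G_1=(\Z/q)^n$. Let $\widehat N$ be the group with generators $[v,s]$, for
$v\in N\backslash G$ and $s\in G$, and relations $[v,s][vs,s']=[v,ss']$. It is the free product of $N$ and a free group, so
it is torsion-free. Recording the initial vertex of a path and its class in $G$ defines a homomorphism
$$\pi_1(\widehat W/\text{vertices of }\widehat\Gamma)\longrightarrow\widehat N .$$
It is equivariant with respect to the deck translation $t$, acting by $[v,s]\mapsto[tv,s]$. An edge $e=(v,x_i)$ of $\widehat\Gamma$
gives an element $x_e=[v,x_i]$.

\begin{lem} \label{derivations}
For each edge $e$ of $\widehat\Gamma$ there is a derivation $\partial_e\co\widehat N\to\Q\widehat N$ with
$\partial_ex_{e'}=\delta_{ee'}$ for all edges $e'$.
\end{lem}

\begin{proof}
Lift $e$ to an edge $\tilde e$ of $\widetilde\Gamma$, starting at $g_e\in G$. Consider the $\Q H$-linear map
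$C_1(\widetilde\Gamma)\to{\mathcal N}$ which sends $\tilde e$ to $1$ and the other $H$-orbits of edges to $0$. A finite acyclic free complex
is contractible, so $H^2(W_H,\Gamma_H;{\mathcal N})=0$. Hence this map extends to a cocycle
$\varphi\co C_1(\widetilde W)\to{\mathcal N}$.

We claim that $\varphi$ vanishes on all loops in $\widetilde W$. For an RFRS group $H$, the $L^2$-Betti numbers are
dimensions over the Linnell skew field ${\mathcal D}(H)$. This is the Ore localization of the twisted Laurent polynomial ring over
${\mathcal D}(N)$; see \cite{Ki}. So both ${\mathcal D}(H)$ and ${\mathcal N}$ lie in the skew field
${\mathbb D}={\mathcal D}(N)((t))$. The inflation map $H^1(H;{\mathbb D})\to H^1(W_H;{\mathbb D})$ is injective. Its
target has dimension $(n-1)[G:H]$, and its source has dimension $b_1^{(2)}(G)\,[G:H]\geq(n-1)[G:H]$. So it is onto. Inflated
cocycles and coboundaries vanish on loops in $\widetilde W$, and the claim follows.

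The coefficient of $1\in H$ in $\varphi$ is therefore the coboundary of a function $f\co G\to\Q$ on the vertices of
$\widetilde W$. It increases by $1$ along $\tilde e$ and is constant along all other edges of $\widetilde\Gamma$. For fixed
$g,s\in G$, the numbers $f(ags)-f(ag)$, $a\in N$, are the coefficients of the elements $a^{-1}$ in a single element of ${\mathcal N}$, so
only finitely many are non-zero. Write $\bar g=[N,g]\in\widehat N$, and set
$$\partial_e[v,s]=\sum_{g\in v}\big(f(gs)-f(g)\big)\,\bar g^{-1}\,\bar g_e .$$
For $g\in v$ one has $[v,s]\,\overline{gs}^{\,-1}=\bar g^{-1}$. It follows that
$\partial_e[v,ss']=\partial_e[v,s]+[v,s]\,\partial_e[vs,s']$. So $\partial_e$ defines a derivation, and it has the required values.
\end{proof}

\subsection{Long segments}
\begin{proof}[Proof of lemma \ref{main lemma}]
The ring homomorphism ${\mathcal N}\to\Q((t))$ shows that $(W_H,\Gamma_H)$ is acyclic over $\Q(t)$. The same then holds over
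$\F_p(t)$ for all but finitely many primes $p$. Fix such a $p\geq5$ which divides no non-zero triple linking number of
$L$. Then $H_2(\widehat W;\F_p)$ is a finitely generated torsion $\F_p[t^{\pm1}]$-module, so it has finite dimension.

The manifold $\partial W_H$ consists of copies of $X$, joined by collars $T^2\times I$. Represent $\psi$ by a map
$W_H\to{\mathbb R}/\Z$ which equals $1/2$ on the copies of $X$, is linear across the collars, and is transverse to $0$. Lift it to
$\widehat W\to{\mathbb R}$. For a large integer $h$ let $\Sigma_h$ be the preimage of $[0,h]$. It is bounded by a part of $\partial\widehat W$ and
two level sets $Z$ and $t^hZ$. By Mayer--Vietoris,
$$b_2(\Sigma_h;\F_p)\leq b_2(\widehat W;\F_p)+2\,b_2(Z;\F_p).$$
Let $V_h$ be the set of vertices of $\widehat\Gamma$ in $\Sigma_h$, and let $E_h$ be the set of edges with both ends in $V_h$. Then
\begin{equation} \label{count}
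|V_h|=h\,[G:H],\qquad |E_h|\geq n|V_h|-{\rm const}.
\end{equation}
We turn $\Sigma_h$ into a cut filling in three steps.

First, each torus of $\partial Z\cup t^h\partial Z$ is parallel to a boundary torus of a copy of $X$ in $\Sigma_h$. Attach
(solid torus)$\times I$ along a bicollar of this torus in $\partial\Sigma_h$, filling in the corresponding component of $L\cup L'$. Attach $1$-handles at
the vertices in $V_h$, joining them in the pattern of a tree. The boundary is now
$$M(J_h)\sqcup Z^-\sqcup t^hZ^+ .$$
Here $J_h$ is a split union of sublinks of $L\cup L'$, one for each vertex in $V_h$. Its components correspond to the ends of
the edges in $E_h$, and they are paired accordingly. The closed manifolds $Z^\pm$ are two Dehn fillings of $Z$ which do not depend on
$h$. The map $\Sigma_h\to B\widehat N$ extends over the new pieces, since the tori have trivial image in $G$ and all vertices have the same image.

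Second, consider a component of $Z^\pm$, and the image $B\subset\widehat N$ of its fundamental group. By Grushko's theorem
$B$ is a free product of a free group and finitely many finitely generated, freely indecomposable, non-cyclic groups $B_j$. The oriented bordism group of $B$ in dimension $3$ is
$H_3(B)=\bigoplus H_3(B_j)$. So $Z^\pm$ is bordant over $\widehat N$ to a manifold $Z_*^\pm$ in which the fundamental group of
each component maps into a subgroup of this last kind. Fix these two bordisms, and glue them to $Z^-$ and, after translation, to $t^hZ^+$.
Keep only the component containing $M(J_h)$.

Third, choose a finitely generated subgroup $A\subset\widehat N$ containing the image of the fundamental group of this manifold. Enlarge it to contain,
for each boundary component other than $M(J_h)$, a finitely generated, freely indecomposable, non-cyclic group containing the image of its
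fundamental group. Restrict the derivations of lemma \ref{derivations} to $A$ and project them to $\Q A$. By lemma \ref{free factor},
$A=F*A'$ with $F$ free on $\{x_e: e\in E_h\}$. The projection $A\to F$ gives a map of our manifold to $\vee_{E_h}S^1$, and on $M(J_h)$ this is the
map defined by the tori, up to homotopy. By the Kurosh theorem, the projection kills all freely indecomposable non-cyclic subgroups. So the map is null-homotopic on
the other boundary components. Cap these off by $4$-manifolds, chosen once for each component of $Z_*^\pm$. The map extends, and
we obtain a cut filling $K_h$ of $M(J_h)$.

Apart from $1$-handles, the pieces added to $\Sigma_h$ and their attaching regions do not depend on $h$. Hence $b_2(K_h;\F_p)$ is bounded.

It remains to estimate $m_p(J_h)$. A selection picks one end of each edge in $E_h$. Call a vertex {\em heavy} if at least $n$ of the ends
at it are selected, and let $\rho$ be the number of heavy vertices. A vertex has at most $2n$ ends, so
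$|E_h|\leq(n-1)|V_h|+(n+1)\rho$. By \eqref{count},
$$\rho\geq(|V_h|-{\rm const})/(n+1).$$
The selected ends at a heavy vertex involve at least $n/2$ different components of $L$. By hypothesis, three of them have
$\bar\mu\not\equiv0$ mod $p$. Choose at least $\rho/(4n^2+1)$ heavy vertices at mutual distance at least $3$ in $\widehat\Gamma$, and
such a triple of edges at each. Since $\widehat\Gamma$ has no loops or multiple edges, each chosen vertex carries exactly three ends of
the chosen edges, and any other vertex carries at most one. Components of $J_h$ which do not all belong to one vertex have
$\bar\mu=0$. So the chosen triples form an isolated family, and $m_p(J_h)\to\infty$.
This completes the proof of lemma \ref{main lemma}, and with it the proof of theorem \ref{main theorem}.
\end{proof}

\begin{proof}[Proof of corollary \ref{two components}]
It suffices to treat $n=2$, since one can add split unknots. We use a covering link argument, as in \cite{CK}. Remove from $S^3$ a ball
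which meets each of the five standard Seifert surfaces of $Wh(L_5)$ in a half-disk. What remains is a tangle $\tau$ of five arcs in a ball, and
each arc by itself is unknotted.

Take an unknot $U$, a disk $\Delta$ and a ball $B$, both disjoint from $U$. Arrange that $\Delta$ has five fingers, that $\Delta\cap B$ consists
of their tips, and that the $j$-th finger winds $2^j$ times around $U$ on its way to $B$. Replace the trivial tangle $\partial\Delta\cap B$ by
$\tau$, matching the tips with the Seifert surfaces along $\partial B$. This turns $\partial\Delta$ into a knot $C$.

The link $U\cup C$ is a good boundary link. Indeed, the exterior of $Wh(L_5)$ is obtained from that of $\tau$ by attaching $2$-handles and a $3$-handle. The
attaching curves of the $2$-handles bound surfaces disjoint from the Seifert surfaces, namely the frontiers of their neighborhoods, so these curves are null-homologous in the free cover. Since $Wh(L_5)$ is good, the kernel $P$ of
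the map from $\pi_1(B\smallsetminus\tau)$ to the free group of rank $5$ is perfect. By van Kampen's theorem, the quotient of the group of $U\cup C$ by the
normal closure of $P$ is the group of the unlink $U\cup\partial\Delta$. This normal closure is perfect, as required.

Suppose $U\cup C$ is slice. The $67$-fold cyclic cover of $D^4$, branched along the disk bounded by $U$, is a rational homology ball with boundary
$S^3$, since $67$ is prime. The lifts $C_i$ of $C$, $i\in\Z/67$, bound disjoint disks in it. Label the lifts of $B$ so that the $j$-th finger of $C_i$ ends in $B_{i+2^j}$.
The sublink formed by the $C_{-2^j}$, $j=1,\ldots,5$, meets $B_0$ in all of $\tau$. It meets any other $B_i$ in at most one arc, because the
differences $2^l-2^j$, $l\neq j$, are distinct and non-zero mod $67$. Straighten these arcs, and retract the lifts of $\Delta$ towards $B_0$. This shows that the
sublink is $Wh(L_5)$, contradicting theorem \ref{main theorem}.
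\end{proof}

\begin{remark} \label{Borromean}
The hypothesis on triple linking numbers enters only in the count of heavy vertices. For the Borromean rings this count does fail. If $\widehat\Gamma$ is
bipartite, one can select the ends of the $x_1$-edges at the even vertices and the ends of the $x_2$-edges at the odd ones. Then no vertex sees all three
components, and $m_p(J_h)=0$. So deciding whether $Wh(Bor)$ is slice requires a further idea.
\end{remark}

\end{document}
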